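\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\newtheorem{problem}{Problem}
\newtheorem{assume}{Assumption}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\supp}{supp}

\title[Sparse recovery from arbitrary Fourier samples]{Predictive algorithms for sparse recovery from arbitrary Fourier samples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sparse recovery, uncertainty principle, Chebotarev's theorem, Prony's method, dynamical sampling}
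\subjclass[2020]{94A20, 94B35, 11R18, 68W30}

\begin{document}

\begin{abstract}
By Tao's uncertainty principle, a $T$-sparse signal of prime length is determined by any $2T+2E$ of its Fourier coefficients, even if $E$ of them are wrong. We show that the signal can be found in deterministic polynomial time, for every sampling set of this optimal size. In particular, a sum of spikes and sines of prime length $p$ can be separated whenever it has at most $p/2$ terms. For prime power lengths and $E=0$, we handle every set of $2T$ frequencies from which recovery is possible. The algorithms treat the wrong coefficients as bursts over a background that varies slowly in the $p$-adic metric.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The paper of Cand\`es, Romberg, and Tao on compressed sensing \cite[Theorem 1.1]{CRT} starts from the following fact. If the length of a signal is prime and at most $T$ of its entries are nonzero, then \emph{any} $2T$ Fourier coefficients determine it. This follows from Chebotarev's theorem that no minor of a Fourier matrix of prime order vanishes \cite{SL,Tao}. The authors remark that the only recovery procedure they know in this generality is a search through all possible supports, and they turn to random sampling sets instead. To our knowledge, no polynomial-time procedure has been found since. We give one, and it also corrects the largest possible number of wrong coefficients.

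We view the wrong coefficients as bursts over a background, as in the work of Aldroubi, Huang, Kornelson, and Krishtal on detecting bursts in an evolving system \cite{AHKK}. They use the generator of the evolution to predict a measurement and then subtract the prediction. Differences of the prediction errors suppress a slowly varying background, and a Prony-type computation finds the burst in what remains. The accuracy is governed by a small time step $\beta$.

A Fourier transform oscillates rapidly, so it does not look like a slowly varying background. Suppose, however, that the length is a power of a prime $p$ and that $\omega$ is the corresponding root of unity. Then $\beta=\omega-1$ is small in the $p$-adic sense, and each successive difference of the Fourier transform gains a factor of $\beta$. Moreover, $p$-adic errors do not accumulate under addition. One can therefore feed each estimate back into the prediction and gain one digit at a time, with no spare measurements.

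\subsection{Problem setting}
Let $N\ge3$ and $\omega=e^{2\pi i/N}$, and identify $\Z_N$ with $\{0,\dots,N-1\}$. For $x\in\C^N$, put
\[
\hat x(j)=\sum_{k\in\Z_N}x_k\omega^{jk},\qquad j\in\Z_N .
\]
We write $\|x\|_0$ for the number of nonzero entries of $x$. Given a set $\Omega\subseteq\Z_N$ and integers $T\ge1$ and $E\ge0$, we observe
\begin{equation}\label{meas}
y_j=\hat x(j)+e_j+\nu_j,\quad j\in\Omega,\qquad
\|x\|_0\le T,\quad \|e\|_0\le E,\quad \|\nu\|_\infty\le\sigma .
\end{equation}
We call the nonzero entries of $e$ \emph{bursts}. Their positions and sizes are arbitrary. Let $F_\Omega=(\omega^{jk})_{j\in\Omega,\,k\in\Z_N}$ and $\Phi=[\,F_\Omega\ \ I\,]$, so that $y=\Phi z+\nu$ with $z=(x,e)$. A vector $z$ that obeys the two sparsity bounds in \eqref{meas} is called \emph{admissible}.

\begin{problem}\label{prob}
Given $N$, $\Omega$, $T$, $E$, $\sigma$, and $y$, compute $z$ in time polynomial in $N$. The answer should be exact if $\sigma=0$, and its error should be proportional to $\sigma$ in general.
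\end{problem}

We solve the problem under either of the following assumptions.

\begin{assume}\label{as1}
The length $N=p$ is prime and $|\Omega|\ge 2T+2E$.
\end{assume}

\begin{assume}\label{as2}
The length $N=p^\alpha$ is a prime power, $E=0$, and $|\Omega|\ge2T$. The set $\Omega$ is \emph{uniformly distributed}: for each $\kappa\le\alpha$, the numbers of its points in any two residue classes modulo $p^\kappa$ differ by at most one.
\end{assume}

For $N=p^\alpha$, a set $\Omega$ is uniformly distributed if and only if every $|\Omega|$ columns of $F_\Omega$ are linearly independent \cite{ACM,DVB,OSW}. Thus Assumption \ref{as2} covers every set of $2T$ frequencies that determines all $T$-sparse signals. The next example shows the limits on any solution of Problem \ref{prob}.

\begin{example}\label{ex}
\upshape
(a) \emph{The number of samples cannot be reduced.} Let $2T\le N$ and $|\Omega|<2T+2E$. By a dimension count, there is $c\ne0$ with $\|c\|_0\le2T$ such that $\hat c$ vanishes at $\min\{|\Omega|,2T-1\}$ points of $\Omega$. Then $(c,-\hat c|_\Omega)$ lies in the kernel of $\Phi$ and is a difference of two admissible vectors.

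(b) \emph{Primality matters when there are bursts.} If $N=t^2$ and $x$ is the indicator of the multiples of $t$, then $\hat x=tx$. Hence recovery fails for $T=E=\sqrt N$, even with $\Omega=\Z_N$.

(c) \emph{Noise can be amplified exponentially.} Let $T\le N/13$, let $\Omega$ consist of the residues of $1-T,\dots,T$, and let $c$ be the coefficient vector of $(1-X)^{2T-1}$. Then $|\hat c|\le(2\pi T/N)^{2T-1}\le2^{1-2T}$ on $\Omega$. Splitting $c$ gives two $T$-sparse signals at distance at least $1$ whose samples differ by at most $2^{1-2T}$.
\end{example}

The polynomial-time guarantees known to us restrict either the sampling set or the sparsity much further. Without bursts, Prony's method applies when $\Omega$ contains an arithmetic progression of length $2T$. The $\ell_1$ method succeeds for every $\Omega$ with $2T(N-|\Omega|)<N$ \cite{DS}, and for most sets of size $O(T\log^2T\log N)$ \cite{HR}.

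With bursts and $\Omega=\Z_N$, Problem \ref{prob} is the problem of separating spikes from sines \cite{DH}. Here the $\ell_1$ method succeeds if $T+E<(\sqrt2-\frac12)\sqrt N$ \cite{EB}, and the algorithm of Dragotti and Lu succeeds if $TE<N/2$ \cite{DL}. The sparse interpolation algorithms of \cite{KP,KY} choose their own sampling points and use on the order of $TE$ of them. The recent Hankel matrix method of \cite{CHWY} requires incoherence and tolerates a fraction of bursts that decreases with the number of terms. In the worst case, none of these results lets both $T$ and $E$ exceed a constant multiple of $\sqrt N$.

We use two models of computation. For arbitrary complex data, we count arithmetic operations and comparisons of real numbers, with $\omega$ available as a constant. For data with entries in $\Q(i,\omega)$, given by rational coordinates, we count bit operations.

\subsection{Main results}
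Our main result, Theorem \ref{main}, solves Problem \ref{prob} in both models under either Assumption \ref{as1} or Assumption \ref{as2}. The algorithm is deterministic and exact for $\sigma=0$. In general, its error is at most $2^{O(N^4)}\sigma$. By Example \ref{ex}(a), the number of samples is optimal. By Example \ref{ex}(c), an exponential factor in the error is unavoidable, although we do not claim that our exponent is the best one.

There are two consequences. First, spikes and sines of prime length $p$ can be separated whenever there are at most $p/2$ of them in total (Corollary \ref{spikes}). Second, for prime power lengths and an arbitrary set $\Omega$, efficient recovery is possible up to half of the sparsity at which the samples determine the signal (Corollary \ref{anyset}). Lengths with two distinct prime factors are not covered.

The proofs are in Section \ref{sec2}. Algorithms \ref{alg1} and \ref{alg2} are predictive algorithms for exact data in $\Q(\omega)$. Algorithm \ref{alg3} reduces complex, noisy data to that case. Section \ref{sec3} traces Algorithm \ref{alg1} on a small example.

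Apart from the burst-and-background viewpoint of \cite{AHKK}, we draw on three earlier ideas. Expansion in powers of $\omega-1$ underlies the standard proofs of Chebotarev's theorem \cite{Fr,SL,Tao}. Digit-by-digit decoding and recurrence synthesis over residue rings appear in \cite{GV,RS}. Frank and Tardos \cite{FT} used lattice reduction to replace a vector by a small integer vector that satisfies the same small linear relations, and Lemma \ref{round} is a cyclotomic version of their device.

\subsection{Cyclotomic toolkit}\label{tool}
From now on, $N=p^\alpha$. Let
\[
K=\Q(\omega),\qquad \OO=\Z[\omega],\qquad \beta=\omega-1 .
\]
We recall some standard facts \cite[Chapters 1 and 2]{Wa}. The ring of integers of $K$ is $\OO$. The element $\beta$ generates the only prime ideal above $p$, and $\OO/\beta\OO=\F_p$. Let $v$ be the valuation of $K$ with $v(\beta)=1$. Then $v(p)=\varphi(N)$, where $\varphi$ is Euler's function. For a vector, $v$ denotes the smallest valuation of an entry.

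The ring $R=\{\gamma\in K:v(\gamma)\ge0\}$ consists of the elements whose coordinates in the basis $1,\omega,\dots,\omega^{\varphi(N)-1}$ have denominators prime to $p$. The residue map $\res:R\to\F_p$ substitutes $1$ for $\omega$ and reduces modulo $p$. Its kernel is $\beta R$. We identify $\F_p$ with the set of digits $\{0,\dots,p-1\}$. Field operations, linear algebra over $K$, and the maps $v$ and $\res$ can all be computed in polynomial time.

The \emph{height} $h(\gamma)$ of $\gamma\in\OO$ is the least value of $\sum_t|\gamma_t|$ over all representations $\gamma=\sum_{t\in\Z_N}\gamma_t\omega^t$ with $\gamma_t\in\Z$. It is subadditive and submultiplicative, and it bounds the modulus of every conjugate of $\gamma$. If $\gamma\ne0$, the norm of $\gamma$ is a nonzero integer divisible by $p^{v(\gamma)}$. Therefore,
\begin{equation}\label{height}
0\le v(\gamma)\le N\log_2h(\gamma),\qquad |\gamma|\ge h(\gamma)^{-(N-1)} .
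\end{equation}
Every $s\times s$ minor of $\Phi$ has height at most $s!$.

We use the following three algorithms.
\begin{enumerate}
\item[(i)] \emph{Prony's method over $\F_p$} \cite{Ma}. If $\delta\in\F_p^p$ and $\|\delta\|_0\le t$, then the sums $\sum_k\delta_kk^m$, $0\le m<2t$, determine $\delta$, and $\delta$ can be computed from them in time polynomial in $p$ and $t$. Here $0^0=1$.
\item[(ii)] \emph{Integer linear systems} \cite{KB}. An integer solution of a linear system with integer coefficients can be found in polynomial time if one exists.
\item[(iii)] \emph{Simultaneous approximation} \cite[Proposition 1.39]{LLL}. Given rational numbers $\xi_1,\dots,\xi_d$ and $0<\epsilon<1$, one can find in polynomial time integers $Q,m_1,\dots,m_d$ with $|m_i-Q\xi_i|\le\epsilon$ and $1\le Q\le2^{d(d+1)/4}\epsilon^{-d}$.
\end{enumerate}

\section{Predictive algorithms}\label{sec2}

The samples in \eqref{meas} are dynamical samples. Indeed, $\hat x(j)=\langle A^jx,g\rangle$, where $A=\operatorname{diag}(\omega^k)$ and $g=(1,\dots,1)$. Write $A=I+\beta D$, so that $D$ plays the role of a generator. Its eigenvalues are
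\[
u_k=1+\omega+\dots+\omega^{k-1}\in\OO,\qquad \res(u_k)=k \bmod p .
\]
The predictions in \cite{AHKK} rely on the pair of samplers $g$ and $D^*g$. We use all the samplers $(D^*)^mg$, whose values on $c\in K^N$ are the \emph{moments}
\[
\mu_m(c)=\sum_kc_ku_k^m,\qquad m\ge0 .
\]
The moments are not measured, but they predict every measurement. By the binomial theorem,
\begin{equation}\label{expand}
\hat c(j)=\sum_{m=0}^{N-1}\binom jm\beta^m\mu_m(c),\quad j\in\Z_N,
\qquad\text{and}\qquad v(\mu_m(c))\ge v(c).
\end{equation}

\subsection{The burst correction algorithm}
In this subsection, Assumption \ref{as1} holds. For a nonempty set $J\subseteq\Omega$ and a function $f$ on $J$, consider the divided difference
\[
[J]f=\sum_{j\in J}\frac{f(j)}{\prod_{i\in J\setminus\{j\}}(j-i)} .
\]
It vanishes on polynomials of degree less than $|J|-1$, and it returns the leading coefficient of a polynomial of degree $|J|-1$. Its weights are units of $R$, because the points of $\Omega$ are distinct modulo $p$. Let $w_j$ be the weights of $[\Omega]$, and let $J_m$ be the set of the $m+1$ smallest points of $\Omega$.

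Algorithm \ref{alg1} examines the difference $r$ between the measurements and their current prediction. Differences of $r$ of high order reveal the next digit of the bursts. Once the bursts are known to $2T$ more digits than the signal, differences of low order reveal the next digit of the signal.

\begin{algorithm}[h]
\caption{Computing $M$ digits of the signal and the bursts for $N=p$.}\label{alg1}
\begin{algorithmic}[1]
\State \textbf{Input:} $y\in R^\Omega$ and an integer $M\ge1$.
\State Set $\tilde x=0$, $\tilde e=0$, and $\ell=\ell'=0$.
\While{$\ell<M$}
\State $r:=y-\Phi(\tilde x,\tilde e)$.
\If{$\ell'<\ell+2T$}
\State $\Gamma_m:=\res\big(\beta^{-\ell'}\sum_{j\in\Omega}w_jj^mr_j\big)$ for $0\le m<2E$.
\State Find $\delta\in\F_p^\Omega$ with $\|\delta\|_0\le E$ and $\sum_j\res(w_j)\delta_jj^m=\Gamma_m$ for $0\le m<2E$.
\State $\tilde e:=\tilde e+\beta^{\ell'}\delta$ and $\ell':=\ell'+1$.
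\Else
\State $\Delta_m:=\res\big(m!\,\beta^{-\ell-m}[J_m]r\big)$ for $0\le m<2T$.
\State Find $\delta\in\F_p^p$ with $\|\delta\|_0\le T$ and $\sum_k\delta_kk^m=\Delta_m$ for $0\le m<2T$.
\State $\tilde x:=\tilde x+\beta^{\ell}\delta$ and $\ell:=\ell+1$.
\EndIf
\EndWhile
\State \textbf{Output:} $\tilde z=(\tilde x,\tilde e)$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm1}
Let Assumption \ref{as1} hold, and let $y=\Phi z$, where $z$ is admissible and has entries in $R$. Then the output of Algorithm \ref{alg1} satisfies $v(z-\tilde z)\ge M$. The running time is polynomial in $N$, $M$, and the bit size of $y$.
\end{theorem}

\begin{proof}
Put $c=x-\tilde x$ and $b=e-\tilde e$, so that $r=\hat c|_\Omega+b$. We show that every pass through the loop preserves the conditions
\begin{equation}\label{inv}
\supp\tilde z\subseteq\supp z,\qquad v(c)\ge\ell,\qquad v(b)\ge\ell',\qquad \ell'\le\ell+2T .
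\end{equation}
They hold at the start. The first one implies $\|c\|_0\le T$ and $\|b\|_0\le E$.

Suppose first that $\ell'<\ell+2T$, and let $m<2E$. For $m'<2T$, the polynomial $j\mapsto j^m\binom j{m'}$ has degree at most $2T+2E-2\le|\Omega|-2$, so $[\Omega]$ annihilates it. Hence only the terms of \eqref{expand} with index at least $2T$ contribute to $\sum_jw_jj^m\hat c(j)$, and
\[
v\Big(\sum_{j\in\Omega}w_jj^m\hat c(j)\Big)\ge\ell+2T>\ell' .
\]
Thus $\Gamma_m$ is well defined, and the background makes no contribution to it:
\[
\Gamma_m=\sum_{j\in\Omega}\res(w_j)\res(\beta^{-\ell'}b_j)\,j^m .
\]
Since $\res(w_j)\neq0$, Prony's method finds $\delta=\res(\beta^{-\ell'}b)$. This vector is supported in $\supp b\subseteq\supp e$, and $v(b-\beta^{\ell'}\delta)\ge\ell'+1$. So \eqref{inv} is preserved.

Suppose next that $\ell'=\ell+2T$, and let $m<2T$. Apply $[J_m]$ to \eqref{expand}. The terms of index less than $m$ vanish. The term of index $m$ gives $\beta^m\mu_m(c)/m!$, and the later terms have valuation at least $\ell+m+1$. The bursts satisfy $v([J_m]b)\ge\ell+2T\ge\ell+m+1$. Consequently,
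\[
\Delta_m=\res\big(\beta^{-\ell}\mu_m(c)\big)=\sum_{k\in\Z_p}\res(\beta^{-\ell}c_k)\,k^m .
\]
Prony's method finds $\delta=\res(\beta^{-\ell}c)$, and \eqref{inv} is preserved as before.

The loop ends with $\ell=M$ and $\ell'=M-1+2T\ge M$, after fewer than $2M+2T$ passes. Each entry of $\tilde z$ is a polynomial in $\beta$ of degree less than $M+2T$ whose coefficients are digits. Therefore, every pass operates on numbers of polynomial size.
\end{proof}

\subsection{The moment prediction algorithm}
In this subsection, Assumption \ref{as2} holds. If $\alpha>1$, the eigenvalues $u_k$ are not distinct modulo $\beta$, and Prony's method over $\F_p$ cannot tell them apart. We avoid separating them. Instead, we fit a linear recurrence to the first $2T$ moments and use it to predict all the others.

Let $n=|\Omega|$, and let $B$ be the square matrix with entries $\binom jm$, $j\in\Omega$, $0\le m<n$.

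\begin{algorithm}[h]
\caption{Computing $M$ digits of the signal for $N=p^\alpha$.}\label{alg2}
\begin{algorithmic}[1]
\State \textbf{Input:} $y\in R^\Omega$ and an integer $M\ge1$.
\State Set $\tilde\mu_m=0$ for $0\le m<N$.
\For{$\ell=1,\dots,M+N^2$}
\State $r_j:=y_j-\sum_{m<N}\binom jm\beta^m\tilde\mu_m$ for $j\in\Omega$.
\State $\tilde\mu_m:=\tilde\mu_m+\beta^{-m}(B^{-1}r)_m$ for $0\le m<2T$.\label{correct}
\State Find $q_i\in\OO$, $q_T=1$, with $v\big(\sum_{i=0}^Tq_i\tilde\mu_{m+i}\big)\ge\ell$ for $0\le m<T$.\label{fit}
\State $\tilde\mu_{m+T}:=-\sum_{i<T}q_i\tilde\mu_{m+i}$ for $m=T,\dots,N-T-1$, in this order.\label{extend}
\EndFor
\State $\tilde x_k:=\frac1N\sum_{j<N}\omega^{-jk}\sum_{m<N}\binom jm\beta^m\tilde\mu_m$ for $k\in\Z_N$.
\State \textbf{Output:} $\tilde z=(\tilde x,0)$.
\end{algorithmic}
\end{algorithm}

In round $\ell$, each new value $\tilde\mu_m$ is reduced modulo $p^\ell R\subseteq\beta^\ell R$ to an element of $\OO$ with coordinates in $[0,p^\ell)$.

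\begin{theorem}\label{thm2}
Let Assumption \ref{as2} hold, and let $y=\Phi z$, where $z$ is admissible and has entries in $R$. Then the output of Algorithm \ref{alg2} satisfies $v(z-\tilde z)\ge M$. The running time is polynomial in $N$, $M$, and the bit size of $y$.
\end{theorem}

Either theorem leads to exact recovery over $K$.

\begin{corollary}\label{exact}
Let Assumption \ref{as1} or \ref{as2} hold. The columns of $\Phi$ indexed by the support of an admissible vector are linearly independent over $\C$. An admissible vector $z$ with entries in $K$ is the only such vector with image $y=\Phi z$, and it can be computed in time polynomial in $N$ and the bit size of $y$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm2}]
We first show that $B^{-1}$ has entries in $R$. By the Vandermonde formula,
\[
\det B=\pm\prod_{i,j\in\Omega,\ i<j}(j-i)\Big/\prod_{0\le i<j<n}(j-i).
\]
The exponent of $p$ in either product is the sum, over $1\le\kappa\le\alpha$, of the number of pairs congruent modulo $p^\kappa$. Both $\Omega$ and $\{0,\dots,n-1\}$ are uniformly distributed sets of size $n$. Their class counts modulo $p^\kappa$ therefore agree up to order, and the two exponents are equal. So the integer matrix $B$ has determinant prime to $p$.

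Write $\mu_m=\mu_m(x)$ and $\varepsilon_m=\mu_m-\tilde\mu_m$. We claim that $v(\varepsilon_m)\ge\ell$ for all $m<N$ after round $\ell$. This is true for $\ell=0$. Assume it for $\ell-1$. By \eqref{expand}, in round $\ell$ we have $r_j=\sum_{m<N}\binom jm\beta^m\varepsilon_m$. Hence
\[
(B^{-1}r)_m=\beta^m\varepsilon_m+\sum_{m'=n}^{N-1}b_{mm'}\beta^{m'}\varepsilon_{m'},\qquad b_{mm'}\in R .
\]
If $m<2T\le n$, then $m'-m\ge1$ throughout the sum. So after line \ref{correct} we have $\tilde\mu_m\equiv\mu_m\pmod{\beta^\ell}$ for $m<2T$.

The monic polynomial
\[
P(X)=X^{T-\|x\|_0}\prod_{k\in\supp x}(X-u_k)=\sum_{i=0}^TP_iX^i
\]
has coefficients in $\OO$ and satisfies $\sum_iP_i\mu_{m+i}=0$ for all $m\ge0$. Thus $q=P$ is a solution in line \ref{fit}. Let $q$ be any solution, and put $\eta_m=\sum_iq_i\mu_{m+i}$. Then $v(\eta_m)\ge\ell$ for $m<T$. The sequence $\eta$ also satisfies $\sum_iP_i\eta_{m+i}=0$, and $P$ is monic. It follows by induction that $v(\eta_m)\ge\ell$ for every $m$. In other words, the true moments obey the recurrence in line \ref{extend} modulo $\beta^\ell$. This proves the claim.

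By \eqref{expand} and Fourier inversion, the output satisfies $v(x-\tilde x)\ge M+N^2-v(N)$. This is at least $M$, since $v(N)=\alpha\varphi(N)\le N^2$.

Finally, line \ref{fit} asks for $q_i,\gamma_m\in\OO$ with
\[
\sum_{i<T}q_i\tilde\mu_{m+i}+\beta^\ell\gamma_m=-\tilde\mu_{m+T},\qquad 0\le m<T .
\]
In coordinates, this is an integer linear system of polynomial size, so it can be solved in polynomial time. The reduction modulo $p^\ell$ keeps all the other numbers of polynomial size.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exact}]
Suppose that two admissible vectors with entries in $K$ have the same image. After multiplication by a power of $\beta$, both have entries in $R$. The relevant algorithm sees only their common image, so the two vectors agree modulo $\beta^M$ for every $M$. Hence they are equal. Taking one of them to be $0$ shows that the columns in question are independent over $K$, and therefore over $\C$.

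To compute $z$, clear denominators so that each $y_j$ lies in $\OO$ and has height at most a known integer $Y\ge1$. By Cramer's rule, every nonzero entry of $z$ is a quotient of two nonzero elements of $\OO$ of height at most $N!\,Y$. By \eqref{height}, its valuation lies in $[-L,L]$, where $L=N\lceil\log_2(N!\,Y)\rceil$. Run the algorithm on $\beta^Ly$ with $M=2L+1$. The support of $z$ consists exactly of the indices at which the output has valuation at most $2L$. The entries of $z$ are then found from a linear system over $K$.
\end{proof}

\subsection{Complex and noisy measurements}
A complex number has no $p$-adic digits, so the two algorithms cannot be applied to general data. However, the column space that contains the data is cut out by linear equations of small height. We use this fact to produce a vector over $\OO$ in the same space, without knowing which space it is.

For a set $S$ of column indices, let $\Phi_S$ be the corresponding submatrix. Put
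\[
H=N!,\qquad d=N|\Omega|,\qquad Q_0=2^{d^2}(8H)^d .
\]
For a complex vector $r$, let $\lambda(r)$ be the largest absolute value of the real and imaginary parts of its entries.

\begin{algorithm}[h]
\caption{Recovery from complex measurements.}\label{alg3}
\begin{algorithmic}[1]
\State \textbf{Input:} $y\in\C^\Omega$ and $\sigma\ge0$.
\State Set $S_0=\emptyset$, $\tilde z=0$, and $r=y$.
\While{$\lambda(r)>2HQ_0\sigma$}
\State Compute $y^\sharp\in\OO^\Omega$ from $r/\lambda(r)$ by Lemma \ref{round}.
\State Compute the admissible $z^\sharp$ with $\Phi z^\sharp=y^\sharp$ by Corollary \ref{exact}.
\State $S_0:=S_0\cup\supp z^\sharp$.
\State Let $\tilde z$ minimize $\|y-\Phi\tilde z\|_2$ among vectors supported in $S_0$.
\State $r:=y-\Phi\tilde z$.
\EndWhile
\State \textbf{Output:} $\tilde z$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{main}
Let Assumption \ref{as1} or \ref{as2} hold, and let $y$ be given by \eqref{meas} with arbitrary complex $x$, $e$, and $\nu$. Then the output of Algorithm \ref{alg3} satisfies
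\begin{equation}\label{err}
\supp\tilde z\subseteq\supp z,\qquad \|z-\tilde z\|_\infty\le5H^{N+1}Q_0\,\sigma\le2^{CN^4}\sigma,
\end{equation}
where $C$ is an absolute constant. In particular, $\tilde z=z$ if $\sigma=0$. The algorithm uses $N^{O(1)}$ real arithmetic operations and comparisons. If $\sigma\in\Q$ and $y$ has entries in $\Q(i,\omega)$, it runs in time polynomial in $N$ and the bit size of the input.
\end{theorem}

\begin{corollary}\label{spikes}
Let $N=p$ be prime, and let $y=\hat x+e$ on $\Z_p$ with $\|x\|_0+\|e\|_0\le p/2$. Then $x$ and $e$ can be computed from $y$ alone with $p^{O(1)}$ operations.
\end{corollary}

\begin{corollary}\label{anyset}
Let $N=p^\alpha$, and let $\Omega\subseteq\Z_N$ be any set on which the Fourier coefficients determine all $2T$-sparse signals. Then every $T$-sparse signal $x$ can be computed from $\hat x|_\Omega$ with $N^{O(1)}$ operations.
\end{corollary}

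\begin{remark}
\upshape
If every nonzero entry of $z$ exceeds the bound in \eqref{err}, then $\supp\tilde z=\supp z$. In that case, $\tilde z$ is the least squares estimate that one would use if the support were known in advance.
\end{remark}

\subsubsection{Rounding to cyclotomic data}
We write $a\cdot r=\sum_{j\in\Omega}a_jr_j$, without complex conjugation.

\begin{lemma}\label{round}
Given $r\in\C^\Omega$ with $1\le\|r\|_\infty\le2$, one can compute, with $N^{O(1)}$ operations, a nonzero vector $y^\sharp\in\OO^\Omega$ of bit size $N^{O(1)}$ with the following property. If $a\in\OO^\Omega$ satisfies
\[
\sum_jh(a_j)\le H\qquad\text{and}\qquad |a\cdot r|\le\frac1{2Q_0},
\]
then $a\cdot y^\sharp=0$.
\end{lemma}

\begin{proof}
Consider the $d$ real numbers $\xi_{j,t}=\operatorname{Re}(\omega^tr_j)$, where $j\in\Omega$ and $t\in\Z_N$. By bisection, approximate each of them by a dyadic rational to within $1/(8HQ_0)$. This takes $N^{O(1)}$ comparisons. Apply the simultaneous approximation algorithm to these rationals with $\epsilon=1/(8H)$. We obtain integers $Q$ and $m_{j,t}$ such that
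\[
1\le Q\le Q_0,\qquad |m_{j,t}-Q\xi_{j,t}|\le\frac1{4H}.
\]
Define
\[
y^\sharp_j=\sum_{t\in\Z_N}m_{j,t}\,\omega^{-t}.
\]
Since $N\ge3$, we have $\sum_t\xi_{j,t}\omega^{-t}=Nr_j/2$. Hence $|y^\sharp_j-QNr_j/2|\le N/(4H)$, and $y_j^\sharp\neq0$ whenever $|r_j|\ge1$.

Now let $a$ be as in the statement. Write $a_j=\sum_ta_{j,t}\omega^t$ with integers $a_{j,t}$ such that $\sum_{j,t}|a_{j,t}|\le H$. For $\tau\in\Z_N$, with indices taken modulo $N$, put
\[
I_\tau=\sum_{j,t}a_{j,t}\,m_{j,t+\tau}\in\Z .
\]
We have $\sum_{j,t}a_{j,t}\xi_{j,t+\tau}=\operatorname{Re}(\omega^\tau\,a\cdot r)$, and so
\[
|I_\tau|\le Q\,|a\cdot r|+\tfrac14\le\tfrac34 .
\]
Thus every $I_\tau$ vanishes, and $a\cdot y^\sharp=\sum_\tau\omega^{-\tau}I_\tau=0$.
\end{proof}

\subsubsection{Analysis of Algorithm \ref{alg3}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S=\supp z$ and $s=|S|$. Then $s\le T+E<|\Omega|$, and $\Phi_S$ has rank $s$ by Corollary \ref{exact}. Fix $s$ independent rows of $\Phi_S$. For each further row, the signed $s\times s$ minors of the resulting $s+1$ rows form a vector $a\in\OO^\Omega$ with
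\begin{equation}\label{rel}
a^{\mathsf T}\Phi_S=0,\qquad \sum_jh(a_j)\le(s+1)!\le H .
\end{equation}
The entry of $a$ at the added row is nonzero. Hence these $|\Omega|-s$ vectors form a basis of the left kernel of $\Phi_S$ over $K$.

Suppose that a pass through the loop starts with $S_0\subseteq S$, and write $\lambda=\lambda(r)$. We show that the pass enlarges $S_0$ and keeps it inside $S$. Since $r=\Phi(z-\tilde z)+\nu$ and $z-\tilde z$ is supported in $S$, each vector $a$ in \eqref{rel} satisfies
\[
|a\cdot r|=|a\cdot\nu|\le H\sigma<\frac{\lambda}{2Q_0}.
\]
Lemma \ref{round}, applied to $r/\lambda$, gives $a\cdot y^\sharp=0$. Therefore $y^\sharp$ lies in the $K$-span of the columns of $\Phi_S$. By Corollary \ref{exact}, the vector $z^\sharp$ is computed correctly and is supported in $S$.

Next, let $\phi$ be a column of $\Phi_{S_0}$. The least squares residual satisfies $\bar\phi\cdot r=0$, and the heights of the entries of $\bar\phi$ add up to at most $N\le H$. Lemma \ref{round} gives $\bar\phi\cdot y^\sharp=0$. Thus the nonzero vector $y^\sharp$ is orthogonal to the range of $\Phi_{S_0}$. It cannot belong to that range, so $\supp z^\sharp\not\subseteq S_0$.

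It follows that the loop ends after at most $s$ passes, with $S_0\subseteq S$. At that point,
\[
\|\Phi(z-\tilde z)\|_\infty\le2\lambda(r)+\sigma\le5HQ_0\sigma .
\]
If $s=0$, then $\tilde z=z=0$. Otherwise, the determinant of the $s$ fixed rows of $\Phi_S$ has modulus at least $H^{-(N-1)}$ by \eqref{height}, and its cofactors have modulus at most $(s-1)!$. Cramer's rule gives
\[
\|z-\tilde z\|_\infty\le H^N\|\Phi(z-\tilde z)\|_\infty .
\]
Since $d\le N^2$, we have $\log_2(H^{N+1}Q_0)=O(N^4)$, and \eqref{err} follows.

Each pass consists of one least squares problem, one application of Lemma \ref{round}, and one application of Corollary \ref{exact} to an input of size $N^{O(1)}$. This proves the bound on the number of operations.

In the bit model, each residual is computed afresh from $y$ by linear algebra over $\Q(i,\omega)$, so it has polynomial size. The second bound in \eqref{height} holds in every cyclotomic field, in particular in the field of $4N$-th roots of unity with $4N$ in place of $N$. Polynomially many bits of approximation therefore decide each comparison.
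\end{proof}

\subsubsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{spikes}]
Tao's uncertainty principle \cite[Theorem 1.1]{Tao} states that $\|c\|_0+\|\hat c\|_0\ge p+1$ for every nonzero $c\in\C^p$. Hence $y$ has only one decomposition with at most $p/2$ terms. If $\|y\|_0\le p/2$, that decomposition is $(0,y)$.

Otherwise, run Algorithm \ref{alg3} with $\Omega=\Z_p$ and $\sigma=0$ for each pair $T\ge1$, $E\ge0$ with $T+E=\lfloor p/2\rfloor$. Abandon any run in which a step fails or the bound on the number of operations is exceeded. By Theorem \ref{main}, some run returns an admissible vector that reproduces $y$. By uniqueness, any such output is $(x,e)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{anyset}]
The set $\Omega$ is nonempty, and we may assume that $\Omega\neq\Z_N$. Let $\kappa<\alpha$ be the largest integer such that $\Omega$ meets every class modulo $p^\kappa$. Within each of these classes, count the classes modulo $p^{\kappa+1}$ that meet $\Omega$. Let $t$ be the smallest count, so that $1\le t\le p-1$.

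From each class modulo $p^\kappa$, choose $t$ points of $\Omega$ that are distinct modulo $p^{\kappa+1}$. The resulting set $\Omega'$ has $tp^\kappa$ points. It is uniformly distributed, because its class counts are all equal for moduli up to $p^\kappa$ and are at most one for larger moduli.

Suppose that the count $t$ is attained by the class of $j_0$, and that its subclasses meeting $\Omega$ are those of $j_1,\dots,j_t$. With $\zeta=e^{2\pi i/p^{\kappa+1}}$, define
\[
f(j)=\mathbf 1_{\{j\equiv j_0\ (\mathrm{mod}\ p^\kappa)\}}\prod_{l=1}^t(\zeta^j-\zeta^{j_l}).
\]
This function vanishes on $\Omega$, and it is not identically zero because $t<p$. The indicator is a combination of $p^\kappa$ characters of $\Z_N$, and the product is a combination of $t+1$ characters. Hence $f=\hat c$ with
\[
0<\|c\|_0\le(t+1)p^\kappa\le2|\Omega'| .
\]
Since $\Omega$ determines all $2T$-sparse signals, we must have $\|c\|_0>4T$. So $|\Omega'|>2T$, and Theorem \ref{main} applies to $\Omega'$.
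\end{proof}

\section{Illustration}\label{sec3}

We trace Algorithm \ref{alg1} on an instance that can be checked by hand. Let $p=5$, $T=E=1$, and $\Omega=\{0,1,2,4\}$. The only nonzero entry of the signal is $x_3=1$, and the only burst is $e_2=1+\omega=2+\beta$. Then
\[
y=(1,\ \omega^3,\ 1+2\omega,\ \omega^2),\qquad
w=\big(-\tfrac18,\ \tfrac13,\ -\tfrac14,\ \tfrac1{24}\big),\qquad \res(w)=(3,2,1,4).
\]

In the first pass, $\res(r)=(1,1,3,1)$ and $(\Gamma_0,\Gamma_1)=(2,4)$. The ratio $\Gamma_1/\Gamma_0=2$ is the position of the burst, and $\Gamma_0/\res(w_2)=2$ is its first digit.

In the second pass, $r\equiv(1,1,1,1)+\beta\,(0,3,2,2)\pmod{\beta^2}$. The weights annihilate the constant vector, and $(\Gamma_0,\Gamma_1)=(1,2)$. The position is again $2$, and the next digit is $1$.

Now $\ell'=\ell+2T$, so the third pass turns to the signal. The residual is $r=(1,\omega^3,\omega,\omega^2)$, which gives $\Delta_0=1$ and $\Delta_1=\res\big((\omega^3-1)/\beta\big)=3$. The first digit of the signal is therefore $1$, at position $3$. After this update the prediction equals $y$, and all later digits are zero.

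\end{document}
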